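# Automatic smoothness of twists over arithmetic étale Lie groupoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for two families of étale Lie groupoids, the Feldman–Moore cohomology of the underlying measured equivalence relation is the singular cohomology of the classifying space of the groupoid. The first family consists of the actions of $S$-arithmetic groups on arbitrary homogeneous spaces of their real points, in degrees below the number of isotropic places in $S$. The second consists of actions of lattices in $\mathrm{SL}_n(\mathbb R)$ on tori and flag manifolds, in a range of degrees growing with $n$. We deduce that, for anisotropic groups with at least four such places, Lie twists and measurable twists have the same classification. We also deduce that, for large $n$, the orbit relation of $\mathrm{SL}_n(\mathbb Z)$ on $\mathbb T^n$ carries exactly two twists, both smooth.

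## 1. Introduction

A Cartan subalgebra gives coordinates for an operator algebra, and it does so in three categories. For von Neumann algebras, the coordinates are a measured equivalence relation $\mathcal R$ and a class in $H^2(\mathcal R;\mathbb T)$ [FM]. For $C^*$-algebras, they are an effective étale groupoid $G$ and a twist $E$ over $G$ [K1, R]. Duwenig and Sims [DS] added the smooth category, by recovering a Lie structure on $E$ from a *smooth Cartan triple* $(A,B,\mathscr N)$. The family $\mathscr N$ of normalisers is extra data. Their theorem does not say when such a family exists. They also leave open whether the Lie structures coming from two families are related by an automorphism of the twist [DS, Remark 5.20].

This paper asks when $\mathscr N$ can be dispensed with. The best one could hope for is that every *measurable* twist comes from exactly one Lie twist. To prove this one must understand $H^2(\mathcal R;\mathbb T)$, and Aaserud and Popa [AP] record the calculation of this group as a well-known open problem. Much more is known in degree one. There Popa and Vaes [PV] treat lattice actions on tori and flag manifolds, and Ioana [I] and Drimbe and Vaes [DV] treat dense subgroups of Lie groups, in each case with nonabelian targets. In higher degrees there are vanishing theorems for Hilbert and $L^p$ coefficients [BS, BBBS], but twists have nonlinear coefficients and no integrability.

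Suppose that a countable group $\Gamma$ acts smoothly and essentially freely on a manifold $M$, with orbit relation $\mathcal R$, and that $A$ is a countable abelian group. Locally constant functions are measurable, so there is a natural map
$$\kappa\colon H^i(E\Gamma\times_\Gamma M;A)\longrightarrow H^i(\mathcal R;A).$$
In general $\kappa$ is far from bijective. For an irrational rotation, its domain is the cohomology of a $2$-torus, whereas $H^2(\mathcal R;A)=0$. We prove that it is bijective in two situations.

In the first, $\Gamma$ is an $S$-arithmetic group and $M$ is *any* homogeneous space of its group of real points. Theorem 4.3 says that $\kappa$ is bijective in all degrees below the number of isotropic places in $S$. No invariant metric or measure is required. For example, the theorem applies in every degree to $\mathrm{PSL}_2(\mathbb Q)$ acting on the circle.

In the second, $\Gamma$ is a lattice in $\mathrm{SL}_n(\mathbb R)$ acting on a partial flag manifold, or $\mathrm{SL}_n(\mathbb Z)$ acting on $\mathbb T^n$. Theorem 5.3 says that $\kappa$ is bijective in degrees at most $q$, provided that $n$ (for the torus) or some step of the flag is at least $(q+4)^2$. To our knowledge, the higher cohomology of these relations had not been calculated.

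We then return to twists. Theorem 6.1 says that, for anisotropic groups with at least four isotropic places in $S$, forgetting the smooth structure is a bijection from Lie twists onto $H^2(\mathcal R;\mathbb T)$. So every von Neumann Cartan pair with relation $\mathcal R$ is the weak closure of a smooth Cartan triple, and the question of Duwenig and Sims has a positive answer for these groupoids. Theorem 6.2 says that $H^2(\mathcal R;\mathbb T)\cong\mathbb Z/2$ for $\mathrm{SL}_n(\mathbb Z)$ acting on $\mathbb T^n$, $n\ge49$.

The proofs have two parts. The analytic part, in Section 3, shows that $r$ commuting actions with spectral gap have *countable* measurable cohomology in degrees below $r$. This is a higher-degree form of Popa's spectral gap argument [P]. The inequality behind it is of the kind known as small-set cosystolic expansion [EK, DLV], which Gohla and Thom [GT] applied to measure-preserving actions. The homological part converts countability into a calculation, using the fact that a connected group acts trivially on a countable cohomology group. Section 2 combines this with Wigner's theorem [W], and Section 4 applies the result to $S$-arithmetic groups. For lattices, Section 5 adds Quillen's method for homological stability. Generic configurations have been used in measurable cohomology in a similar way in [Mon, BBBS]. An appendix states the results that we quote.

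## 2. Preliminaries: measurable cohomology of étale Lie groupoids

In this section we define the comparison map and work out how it behaves under quotients by Lie groups.

Manifolds are Hausdorff and second countable, and carry their Lebesgue measure class. For a Polish abelian group $A$, we write $L^0(Y,A)$ for the Polish group of measurable maps $Y\to A$ modulo null sets. On a manifold, $W\mapsto L^0(W,A)$ is a flabby sheaf $\mathcal L_A$. It contains the constant sheaf $A$ and, when $A$ is $\mathbb R$ or $\mathbb T$, the sheaf $\mathcal C^\infty_A$ of smooth functions. Sections of all these sheaves pull back along submersions.

Suppose that a countable group $\Gamma$ acts smoothly on $Y$. We write $H^*_\Gamma(Y;\mathcal F)$ for equivariant sheaf cohomology, that is, the cohomology of the étale Lie groupoid $\Gamma\ltimes Y$. Then
$$H^*_\Gamma(Y;A)=H^*(E\Gamma\times_\Gamma Y;A),\qquad H^*_\Gamma(Y;\mathcal L_A)=H^*(\Gamma,L^0(Y,A)).$$
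If the action is essentially free, the second group is the Feldman–Moore cohomology $H^*(\mathcal R;A)$ of the orbit relation.

**Definition 2.1.** Fix a countable abelian group $A$. Let $\kappa^i\colon H^i_\Gamma(Y;A)\to H^i_\Gamma(Y;\mathcal L_A)$ be induced by the inclusion of sheaves, and put $\mathcal Q^i(Y)=H^i_\Gamma(Y;\mathcal L_A/A)$.

There is an exact sequence
$$0\to\operatorname{coker}\kappa^i\to\mathcal Q^i(Y)\to\ker\kappa^{i+1}\to0.\tag{2.1}$$
So if $\mathcal Q^i(Y)=0$ for all $i\le q$, then $\kappa^i$ is bijective for all $i\le q$. Note that $\mathcal Q^*(\mathrm{pt})=0$.

**Lemma 2.2.** *Suppose that $Y'\to Y$ is a surjective $\Gamma$-equivariant fibre bundle, and let $Y'_j$ be its $(j+1)$-fold fibre product. Let $\mathcal F$ be $A$, $\mathcal C^\infty_{\mathbb R}$, $\mathcal L_A$, $\mathcal L_{\mathbb R}$ or $\mathcal L_A/A$. Then $H^*_\Gamma(Y;\mathcal F)$ is the cohomology of the semi-simplicial manifold $Y'_\bullet$. In particular, there is a spectral sequence*
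$$E_1^{j,i}=H^i_\Gamma(Y'_j;\mathcal F)\Longrightarrow H_\Gamma^{i+j}(Y;\mathcal F).$$

*Proof.* The assertion is local on $Y$, so we may ignore $\Gamma$ and assume that $Y'=Y\times W$. For $A$ and $\mathcal C^\infty_{\mathbb R}$, inserting a fixed $w\in W$ as the first coordinate contracts the augmented complex. For measurable functions, Fubini's theorem shows that inserting almost any $w$ gives a primitive of a given cocycle. The five lemma handles $\mathcal L_A/A$. ∎

**Lemma 2.3.** *Suppose that $C^\bullet$ is a complex of Polish abelian groups, that $B=H^i(C^\bullet)$, and that $W$ is a nonempty manifold. Then $B\to H^i(L^0(W,C^\bullet))$ is injective. If $B$ is countable, then it is discrete and $H^i(L^0(W,C^\bullet))=L^0(W,B)$.*

*Proof.* For injectivity, evaluate a measurable family of primitives at a generic point. If $B$ is countable, the coboundaries form an analytic subgroup of countable index in the cocycles, so they are open by Pettis's theorem. A measurable family of cocycles therefore has a measurable family of classes, and every element of $L^0(W,B)$ arises in this way. If the classes vanish, von Neumann's selection theorem gives a measurable family of primitives. ∎

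**Proposition 2.4.** *Suppose that a Lie group $J$ acts freely and properly on $Y$, commuting with $\Gamma$. Write $B^i=H^i_\Gamma(Y;\mathcal L_A)$, and fix $q\ge0$.*

1. *Suppose that $B^i$ is countable and $\mathcal Q^i(Y)=0$ for all $i<q$. Then $\mathcal Q^i(Y/J)=0$ for $i<q$, and $\mathcal Q^q(Y/J)\to\mathcal Q^q(Y)$ is injective.*
2. *Suppose in addition that $B^q$ is countable and $J$ is connected. Then $\mathcal Q^q(Y/J)\to\mathcal Q^q(Y)$ is bijective. In particular, $J$ acts trivially on $\mathcal Q^q(Y)$.*
3. *If $J$ is connected and $B^i$ is countable for all $i\le q$, then $H^q_\Gamma(Y/J;\mathcal L_A)$ is countable.*

*Proof.* The fibre products of $Y\to Y/J$ form the semi-simplicial manifold $Y\times J^\bullet$, which projects onto the nerve $J^\bullet$ of $J$. Let $\mathcal H^i(\mathcal F)$ be the sheaf on $J^\bullet$ generated by $W\mapsto H^i_\Gamma(Y\times W;\mathcal F)$. By Lemma 2.2 there is a Leray spectral sequence
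$$H^p(J^\bullet;\mathcal H^i(\mathcal F))\Longrightarrow H^{p+i}_\Gamma(Y/J;\mathcal F).$$
The sheaf $\mathcal H^i(A)$ is constant, with stalk $H^i_\Gamma(Y;A)$. By Lemma 2.3, $B^i$ embeds in $\mathcal H^i(\mathcal L_A)$. If $B^i$ is countable, then it is a discrete $J$-module and $\mathcal H^i(\mathcal L_A)=\mathcal L_{B^i}$. In that case we have exact sequences of sheaves
$$0\to\mathcal L_{B^i}/\operatorname{im}\kappa^i\to\mathcal H^i(\mathcal L_A/A)\to\ker\kappa^{i+1}\to0,$$
$$0\to\operatorname{coker}\kappa^i\to\mathcal L_{B^i}/\operatorname{im}\kappa^i\to\mathcal L_{B^i}/B^i\to0.$$
By Wigner's theorem (A.2), the sheaf $\mathcal L_{B^i}/B^i$ has no cohomology on $J^\bullet$.

(1) For $i<q$, these sequences and (2.1) show that $\mathcal H^i(\mathcal L_A/A)$ has no cohomology. So $\mathcal Q^i(Y/J)=0$ for $i<q$, and $\mathcal Q^q(Y/J)=H^0(J^\bullet;\mathcal H^q(\mathcal L_A/A))$. This is a subgroup of the group of sections over the point $J^0$, which is $\mathcal Q^q(Y)$.

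(2) Since $J$ is connected, it acts trivially on $\operatorname{coker}\kappa^q$ and $\ker\kappa^{q+1}$, and $H^1(BJ;\operatorname{coker}\kappa^q)=0$. So the two sequences give an exact sequence
$$0\to\operatorname{coker}\kappa^q\to\mathcal Q^q(Y/J)\to\ker\kappa^{q+1}\to0.$$
Compare this with (2.1).

(3) By (A.2), the relevant terms of the spectral sequence for $\mathcal L_A$ are the groups $H^p(BJ;B^i)$. They are countable because $BJ$ has finite type. ∎

## 3. Commuting actions with spectral gap

This section contains the analysis. Its goal is to show that small cocycles for a product of $r$ groups are coboundaries in degrees below $r$.

**Definition 3.1.** An *expanding system of length $r$* is a measure-preserving action of a product $P=P_1\times\dots\times P_r$ of locally compact second-countable groups on a standard probability space $(X,\mu)$, such that:

- **(E1)** each $P_i$ acts on a contractible, locally finite simplicial complex $T_i$ with finitely many orbits of simplices, and the stabiliser of each simplex is compact and open and fixes it pointwise;
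- **(E2)** compact open subgroups of $P$ act freely on $X$; and
- **(E3)** no $P_i$ has almost invariant vectors in the space $L^2_0(X)$ of functions of mean zero.

By (E3), for each $i$ and each $\lambda>0$, some compactly supported probability measure on $P_i$ acts on $L^2_0(X)$ with norm at most $\lambda$. Orient the cells of $T=T_1\times\dots\times T_r$ invariantly. For a $P$-module $W$, let $C^\bullet(W)$ be the complex of $P$-equivariant cellular cochains of $T$ with values in $W$.

Fix a countable abelian group $A$ and a symmetric subadditive function $\rho$ on $A$, with $\rho(0)=0$ and $\rho(a)\ge1$ for $a\neq0$. We will use two examples: $\rho=1$ off $0$, and $\rho=|\cdot|$ on $\mathbb Z$. Put $\|f\|=\|\rho\circ f\|_{L^2}$ for $f\in L^0(X,A)$, and let $V$ be the complete normed group on which this is finite.

For $0\le k\le r$, write $P'=P_1\times\dots\times P_k$, $T'=T_1\times\dots\times T_k$ and $P''=P_{k+1}\times\dots\times P_r$. For a compact open subgroup $U\le P''$, let $C_k^\bullet(U)$ be the complex of $P'$-equivariant cochains of $T'$ with values in $V^U$, with differential $d'$. Let $C_k^\bullet$ be the union of these complexes over all $U$. Put $\|z\|^2=\sum_\sigma\|z(\sigma)\|^2$, where $\sigma$ runs over representatives of the $P'$-orbits of cells. This norm does not depend on $U$ and is $P''$-invariant. Cochains of negative degree are zero.

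We prove the following statement by induction on $k$.

> **(I$_k$)** There are $\varepsilon_0,C_0>0$ such that, for all $U$, all $q<k$ and all $z\in C^q_k(U)$ with $\|z\|\le\varepsilon_0$, there is $a\in C^{q-1}_k(U)$ with $\|a\|\le C_0\|z\|$ and $\|z-d'a\|\le C_0\|d'z\|$.

Constants never depend on $U$. We write $O(t)$ for a cochain or number of size at most a constant times $t$. The first lemma restores invariance under $U$ at a cost independent of the index.

**Lemma 3.2.** *Suppose that (I$_k$) holds. Then there are $\varepsilon_1,C_1>0$ with the following property. If $U'\le U$, $y\in C^k_k(U)$ and $a'\in C_k^{k-1}(U')$ with $\|a'\|\le\varepsilon_1$, then there is $a\in C^{k-1}_k(U)$ with $\|a\|\le C_1\|a'\|$ and $\|y-d'a\|\le C_1\|y-d'a'\|$.*

*Proof.* We may assume that $k\ge1$. Put $\Sigma=U/U'$ and $e=\|y-d'a'\|$. Let $D^{j,i}$ be the group of $U$-equivariant maps $\Sigma^{j+1}\to C^i_k$, so that $D^{-1,i}=C^i_k(U)$. Let $\delta$ be the simplicial differential, which commutes with $d'$. Write $\|\cdot\|_\infty$ and $\|\cdot\|_2$ for the maximum and the root mean square of the norm over $\Sigma^{j+1}$.

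We claim that for $j\ge0$ and $c\in D^{j,i}$, there is $h\in D^{j-1,i}$ with
$$\|h\|_2\le2\|c\|_2\quad\text{and}\quad\|c-\delta h\|_2\le2\|\delta c\|_2.\tag{3.1}$$
For each representative cell $\sigma$, use (E2) to choose a Borel transversal for the action of $\operatorname{St}(\sigma)\times U$ on $X$. Each $s\in\Sigma$ determines a $P'$-invariant, $U$-equivariant map $(\sigma,x)\mapsto s(\sigma,x)\in\Sigma$ that equals $s$ on these transversals. Define
$$h_s(s_1,\dots,s_j)(\sigma)(x)=c\big(s(\sigma,x),s_1,\dots,s_j\big)(\sigma)(x).$$
Then $c-\delta h_s$ is obtained from $\delta c$ by the same formula. For fixed $(\sigma,x)$, the map $s\mapsto s(\sigma,x)$ permutes $\Sigma$. So the averages over $s$ of $\|h_s\|_2^2$ and $\|c-\delta h_s\|_2^2$ are $\|c\|_2^2$ and $\|\delta c\|_2^2$. Markov's inequality gives an $s$ satisfying (3.1).

Define $c_0\in D^{0,k-1}$ by $c_0(uU')=ua'$. Then $\|d'c_0-\delta y\|_\infty=e$, so $\|d'\delta c_0\|_\infty\le2e$. Apply (I$_k$) to one tuple in each $U$-orbit, with its stabiliser in place of $U$. Repeating this, we obtain $c_j\in D^{j,k-1-j}$ for $1\le j\le k$ with
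$$\|c_j\|_\infty=O(\|a'\|),\qquad\|\delta c_{j-1}-d'c_j\|_\infty=O(e).$$
Each step is possible because $d'\delta c_j=\delta(d'c_j-\delta c_{j-1})=O(e)$, and because $\varepsilon_1$ is small. Note that $c_k=0$.

Now put $h_k=h_{k+1}=0$. For $j=k-1,\dots,0$, let $h_j$ be the result of applying (3.1) to $c_j-d'h_{j+1}$. By downward induction, in the norm $\|\cdot\|_2$,
$$\delta(c_j-d'h_{j+1})=\delta c_j-d'c_{j+1}+O(e)=O(e),$$
and hence $c_j-d'h_{j+1}-\delta h_j=O(e)$ and $h_j=O(\|a'\|)$. Applying $d'$ when $j=0$ gives $\delta(y-d'h_0)=O(e)$. Since $\delta$ is isometric on $D^{-1,k}$, we may take $a=h_0$. ∎

A cochain $z\in C^q_{k+1}(U)$ has a component $z_\tau\in C_k^{q-j}(\operatorname{St}(\tau)\times U)$ for each $j$-simplex $\tau$ of $T_{k+1}$. We write $d$ for the differential of $C^\bullet_{k+1}(U)$, so that $(dz)_\tau=d'z_\tau\pm z_{\partial\tau}$. The next lemma is where the spectral gap enters. We move a component of $z$ far away from itself, and cut the resulting cobounding cochain in two.

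**Lemma 3.3.** *Suppose that $k<r$ and that (I$_k$) holds. Then there are $\varepsilon_2,C_2>0$ with the following property. If $z\in C^k_{k+1}(U)$ satisfies $\|z\|\le\varepsilon_2$ and $v$ is a vertex of $T_{k+1}$, then there is $a\in C_k^{k-1}(\operatorname{St}(v)\times U)$ with*
$$\|a\|\le C_2(\|z_v\|+\|dz\|),\qquad\|z_v-d'a\|\le\tfrac12\|z_v\|+C_2\|dz\|.$$

*Proof.* It suffices to consider one vertex from each orbit. Put $y=z_v$, $\eta=\|dz\|$ and $\theta=1/(6C_1)$. Give the set of cells of $T'$ the graph metric in which each cell is adjacent to its faces of codimension one. We fix an integer $N$ below, depending only on $\theta$, $C_0$ and $T'$.

*Step 1: moving $y$ off itself.* Put $u(\sigma,x)=\rho(y(\sigma)(x))$. Let $\tilde u(\sigma,x)$ be the sum of $u(\sigma',x)$ over the $k$-cells $\sigma'$ within distance $N$ of $\sigma$. Then $\|\tilde u\|^2\le C_N\|y\|^2$ for some constant $C_N$. Since $\tilde u\ge1$ on its support, the support of each $\tilde u(\sigma,\cdot)$ has measure at most $C_N\|y\|^2$.

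Choose $\lambda>0$ with $2\lambda C_N\le\theta^2$, and a compactly supported probability measure $\nu$ on $P_{k+1}$ of norm at most $\lambda$ on $L_0^2(X)$. Assume that $C_N\varepsilon_2^2\le\lambda$. Bounding the mean of $\tilde u(\sigma,\cdot)$ by the Cauchy–Schwarz inequality, we obtain
$$\int\langle\tilde u,g\tilde u\rangle\,d\nu(g)\le(\lambda+C_N\|y\|^2)\|\tilde u\|^2\le\theta^2\|y\|^2.$$
Fix $g\in\operatorname{supp}\nu$ with $\langle\tilde u,g\tilde u\rangle\le\theta^2\|y\|^2$.

Let $\Omega_0$ be the set of pairs $(\sigma,x)$ such that $\sigma$ is a $k$-cell and $u>g\tilde u$ at $(\sigma,x)$. Let $\Omega_j$ be the $j$-neighbourhood of $\Omega_0$ in the variable $\sigma$. Off $\Omega_0$ we have $u^2\le\tilde u\cdot g\tilde u$. If a $k$-cell $\sigma$ is within distance $N$ of $\sigma_0$ and $(\sigma_0,x)\in\Omega_0$, then
$$(gu)(\sigma,x)\le(g\tilde u)(\sigma_0,x)<u(\sigma_0,x)\le\tilde u(\sigma,x).$$
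So $(gu)^2\le\tilde u\cdot g\tilde u$ on $\Omega_N$. Therefore
$$\|1_{\Omega_0^c}\,y\|\le\theta\|y\|,\qquad\|1_{\Omega_N}\,gy\|\le\theta\|y\|.\tag{3.2}$$

*Step 2: a cobounding cochain.* The vertices $v$ and $gv$ are joined by an edge path of bounded length. Summing the components of $z$ along it, with signs, gives $b\in C_k^{k-1}$ with $b=O(\|z\|)$ and
$$d'b=gy-y+O(\eta).$$
If $\varepsilon_2$ is small, (I$_k$) lets us change $b$ by a coboundary so that
$$\|b\|\le C_0\|d'b\|\le2C_0\|y\|+O(\eta).$$
The coefficient of $\|y\|$ here does not depend on $N$ or $\nu$.

*Step 3: cutting.* The cochain $d'(1_{\Omega_j}b)-1_{\Omega_j}d'b$ involves only the values of $b$ at distance $j$ or $j+1$ from $\Omega_0$. Its norm is at most $C_3$ times the norm of that part of $b$, where $C_3$ depends only on $T'$. So for some $j<N$ its norm is at most $C_3\sqrt{2/N}\,\|b\|$. We choose $N$ at the outset so that $2C_0C_3\sqrt{2/N}\le\theta$.

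Put $a'=-1_{\Omega_j}b$. This lies in $C_k^{k-1}(U')$ for some open $U'\le\operatorname{St}(v)\times U$. Up to an error of norm at most $\theta\|y\|+O(\eta)$, the cochain $y-d'a'$ equals $1_{\Omega_j^c}y+1_{\Omega_j}gy$. By (3.2),
$$\|y-d'a'\|\le3\theta\|y\|+O(\eta),\qquad\|a'\|\le2C_0\|y\|+O(\eta).$$
For small $\varepsilon_2$, Lemma 3.2 now gives $a$. ∎

**Theorem 3.4.** *Every expanding system of length $r$ satisfies (I$_r$).*

*Proof.* Statement (I$_0$) is vacuous. Suppose that (I$_k$) holds and $k<r$. Fix a sufficiently small $z\in C^q_{k+1}(U)$ with $q\le k$, and put $\eta=\|dz\|$. We will subtract from $z$ coboundaries of cochains of total norm $O(\|z\|)$. This leaves $\eta$ unchanged and keeps all cochains small. We always make our choices on orbit representatives and extend equivariantly.

We first arrange that $\zeta=\max_v\|z_v\|$ is $O(\eta)$, where $v$ runs over the vertices of $T_{k+1}$. If $q<k$, this follows from (I$_k$), since $d'z_v=(dz)_v$. Suppose that $q=k$. As long as $\zeta>4C_2\eta$, Lemma 3.3 lets us subtract the coboundary of a cochain of norm $O(\zeta)$ and so reduce $\zeta$ by a factor $3/4$. The corrections are dominated by a geometric series. The process stops if $\eta>0$. If $\eta=0$, it converges by completeness to a cochain with $\zeta=0$.

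Now suppose that $1\le j\le q$, and that the components of $z$ on simplices of dimension below $j$ are $O(\eta)$. For a $j$-simplex $\tau$ we then have $d'z_\tau=O(\eta)$. Since $z_\tau$ has degree $q-j<k$, we can use (I$_k$) to make $z_\tau=O(\eta)$. This changes only components on simplices of dimensions $j$ and $j+1$. After the step $j=q$ we have $z=O(\eta)$, which proves (I$_{k+1}$). ∎

**Corollary 3.5.** *Consider an expanding system of length $r$.*

1. *If $A$ is countable and $q<r$, then $H^q(C^\bullet(L^0(X,A)))$ is countable.*
2. *There is a bounded operator $h$ on $C^\bullet(L^2_0(X))$ such that $z=dhz$ for every cocycle $z$ of degree below $r$. It commutes with every unitary of $L_0^2(X)$ that commutes with $P$.*
3. *The complex $C^\bullet(L^0(X,\mathbb R))/C^\bullet(\mathbb R)$ has no cohomology in degrees at most $r-2$.*

*Proof.* (1) Take $\rho=1$ off $0$. By Theorem 3.4, the coboundaries are open in the separable group of cocycles.

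(2) Write $d=\sum_i d_i$ according to the factors of $T$. Each $d_i$ is a matrix over the von Neumann algebra generated by $P_i$, so it anticommutes with $d_j$ and $d_j^*$ for $j\ne i$. Hence the Laplacian is $\Delta=\sum_i(d_id_i^*+d_i^*d_i)$, and each summand preserves multidegrees. In total degree below $r$, each multidegree has some entry $i$ equal to zero. There $d_i$ is bounded below, by (E3) and connectedness of $T_i$. So $\Delta$ is invertible in these degrees. Take $h=d^*\Delta^{-1}$ there, and $h=0$ in higher degrees.

(3) By (2), it suffices to prove the assertion with $L^2(X,\mathbb R)$ in place of $\mathbb R$. Suppose that $c$ is a measurable real $q$-cochain with $q\le r-2$, and that $dc$ is square integrable. For $R>0$, let $z$ be obtained from $c/R$ by rounding to the nearest integer. As $R\to\infty$, the measures of the supports of $z$ and $dz$ tend to $0$. Moreover $|dz|\le|dc|/R+O(1)$ pointwise, so $\|dz\|_{L^2}\to0$.

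For large $R$, Theorem 3.4 with $\rho=|\cdot|$, applied in degree $q+1$, gives an integral cochain $b$ with $db=dz$ and $\|b\|_{L^2}\to0$. Then $z-b$ is a cocycle with small support. Theorem 3.4 with $\rho=1$ off $0$ gives $z-b=da$. Thus $c/R-da=(c/R-z)+b$ is square integrable. ∎

## 4. Étale Lie groupoids of $S$-arithmetic groups

We now prove the first comparison theorem, together with a version for smooth coefficients.

**Notation 4.1.** Let $\mathbf G$ be an absolutely almost simple, simply connected linear algebraic group over a number field $K$. Let $S$ be a set of finite places of $K$. Let $r\le\infty$ be the number of places in $S$ at which $\mathbf G$ is isotropic, and assume that $r\ge1$. Fix a central subgroup $Z$ of $\mathbf G(\mathcal O_S)$, and put
$$\Gamma=\mathbf G(\mathcal O_S)/Z,\qquad L=\mathbf G(K\otimes_{\mathbb Q}\mathbb R)/Z.$$
Then $\Gamma$ is a dense subgroup of the connected Lie group $L$. Fix any closed subgroup $H\le L$, and put $M=L/H$.

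If $S$ is finite, let $T_1,\dots,T_r$ be the Bruhat–Tits buildings at the isotropic places in $S$. Let $P_i$ be the image in $\operatorname{Aut}(T_i)$ of the corresponding group $\mathbf G(K_v)$, and put $X=\Gamma\backslash(L\times P)$.

**Lemma 4.2.** *Suppose that $S$ is finite. Then the action of $P$ on $X$ is an expanding system of length $r$. For every Polish abelian group $A$, the complex $C^\bullet(L^0(X,A))$ computes $H^*_\Gamma(L;\mathcal L_A)$.*

*Proof.* Conditions (E1) and (E3) follow from (A.4). Since $\Gamma$ embeds in $L$, the group $P$ acts freely on $X$, which gives (E2).

The stabiliser in $\Gamma$ of a cell of $T$ is discrete in $L$, so its higher cohomology with coefficients in $L^0(L,A)$ vanishes. As $T$ is contractible, $H^*(\Gamma,L^0(L,A))$ is computed by the $\Gamma$-equivariant cochains $z$ of $T$ with values in $L^0(L,A)$. The formula $\hat z(\sigma)(\Gamma(l,p))=z(p\sigma)(l)$ identifies these with $C^\bullet(L^0(X,A))$. ∎

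**Theorem 4.3.** *In the situation of Notation 4.1, suppose that $A$ is a countable abelian group. Then $\mathcal Q^i(M)=0$ for all $i<r$. In particular,*
$$\kappa^i\colon H^i(E\Gamma\times_\Gamma M;A)\to H^i(\Gamma,L^0(M,A))$$
*is bijective for all $i<r$.*

*Proof.* First suppose that $S$ is finite. By Lemma 4.2 and Corollary 3.5(1), $H^i_\Gamma(L;\mathcal L_A)$ is countable for $i<r$. Let $J=L$ act on $Y=L$ by right translation. By induction on $q<r$, Proposition 2.4(2) gives $\mathcal Q^q(L)\cong\mathcal Q^q(\mathrm{pt})=0$. Proposition 2.4(1), with $J=H$, then gives $\mathcal Q^i(M)=0$ for $i<r$.

If $S$ is infinite, then $\Gamma$ is the increasing union of the groups $\Gamma_j$ attached to finite subsets of $S$. For every equivariant sheaf $\mathcal F$, there is a Milnor exact sequence
$$0\to{\varprojlim}^1H^{i-1}_{\Gamma_j}(M;\mathcal F)\to H^i_\Gamma(M;\mathcal F)\to\varprojlim H^i_{\Gamma_j}(M;\mathcal F)\to0.\tag{4.1}$$
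For $\mathcal F=\mathcal L_A/A$ and $i<r$, both towers are eventually zero. ∎

**Theorem 4.4.** *In the situation of Notation 4.1, suppose that $\mathbf G$ is anisotropic over $K$. Then $H^i_\Gamma(M;\mathcal C^\infty_{\mathbb T})\to H^i_\Gamma(M;\mathcal L_{\mathbb T})$ is bijective for all $i\le r-2$.*

*Proof.* We show that $\mathcal L_{\mathbb T}/\mathcal C^\infty_{\mathbb T}$ has no cohomology in these degrees. By (4.1), we may assume that $S$ is finite. There is an exact sequence
$$0\to\mathcal L_{\mathbb Z}/\mathbb Z\to\mathcal L_{\mathbb R}/\mathcal C^\infty_{\mathbb R}\to\mathcal L_{\mathbb T}/\mathcal C^\infty_{\mathbb T}\to0.$$
So by Theorem 4.3 it suffices to show that $H^i_\Gamma(M;\mathcal C^\infty_{\mathbb R})\to H^i_\Gamma(M;\mathcal L_{\mathbb R})$ is bijective for $i\le r-2$ and injective for $i=r-1$.

Apply Lemma 2.2 to $L\to M$, so that $E_1^{j,i}=H^i_\Gamma(L\times H^j;\mathcal F)$. Since $\Gamma$ is dense in $L$, the row $i=0$ is the complex of smooth, respectively measurable, real cochains of $H$. By (A.3), these two complexes have the same cohomology. It is therefore enough to show that the rows $1\le i\le r-2$ vanish for $\mathcal L_{\mathbb R}$, and that the rows $1\le i\le r-1$ vanish for $\mathcal C^\infty_{\mathbb R}$.

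The quotient $P\backslash T$ is a product of simplices, so $C^\bullet(\mathbb R)$ has no cohomology in positive degrees. The assertion for $\mathcal L_{\mathbb R}$ now follows from Corollary 3.5(3) and Lemmas 4.2 and 2.3.

For $\mathcal C^\infty_{\mathbb R}$, the argument of Lemma 4.2 shows that $H^*(\Gamma,C^\infty(L))$ is computed by equivariant cochains of $T$ with values in $C^\infty(L)$. The quotient of $X$ by a cell stabiliser is a closed manifold, because $\mathbf G$ is anisotropic. So these cochains are exactly the smooth vectors for the right action of $L$ on
$$C^\bullet(L^2(X))=C^\bullet(\mathbb R)\oplus C^\bullet(L^2_0(X)).$$
The operator $h$ of Corollary 3.5(2) commutes with $L$, so it acts continuously on smooth vectors. Hence every smooth family of cocycles of degree $1\le i\le r-1$, parametrised by $H^j$, has a smooth family of primitives. ∎

**Example 4.5.** Let $\mathcal R$ be the orbit relation of $\mathrm{PSL}_2(\mathbb Q)$ on the real projective line. Let $\widetilde\Gamma$ be the group of lifts of its elements to the universal cover. The Borel construction is a classifying space for $\widetilde\Gamma$. So $H^i(\mathcal R;A)\cong H^i(\widetilde\Gamma,A)$ for every $i$ and every countable $A$.

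## 5. Étale Lie groupoids of lattices

For a lattice, the translation action on the ambient group is proper, and its measurable cohomology is uncountable already in degree zero. We replace the argument of Section 4 by a stability argument, in which the stabiliser shrinks one step at a time.

**Notation 5.1.** Let $n\geq3$. Either $L=\mathrm{SL}_n(\mathbb R)$ and $\Gamma\le L$ is any lattice, or $L=\mathbb R^n\rtimes\mathrm{SL}_n(\mathbb R)\le\mathrm{SL}_{n+1}(\mathbb R)$ and $\Gamma=\mathbb Z^n\rtimes\mathrm{SL}_n(\mathbb Z)$. Put $X=\Gamma\backslash L$.

For $k\le n$, let $S_k$ be the upper left copy of $\mathrm{SL}_k(\mathbb R)$. A subgroup of $L$ has *type $k$* if it equals $S_kN$ for a connected unipotent subgroup $N$ normalised by $S_k$. In particular, $L$ has type $n$. Write $\mathcal Q^i[H]=\mathcal Q^i(L/H)$. For $H'\le H$, we call the pull-back $\mathcal Q^i[H]\to\mathcal Q^i[H']$ *restriction*.

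Let $F$ be a discrete free subgroup of rank two in $\mathrm{SL}_2(\mathbb R)$. When $m+2r\le n$, embed $S_m\times F^r$ block diagonally in $S_{m+2r}$. By (A.5), the action of $F^r$ on $X$ is an expanding system of length $r$, with the $T_i$ being Cayley trees. So (A.1) and Corollary 3.5(1) show that
$$H^i_\Gamma(L/F^r;\mathcal L_A)\cong H^i(F^r,L^0(X,A))\ \text{ is countable for } i<r.\tag{5.1}$$
Suppose that $H$ has type $k$ or equals $S_m\times F^r$. Then $L/H$ has finitely generated homology in each degree, and $\Gamma$ has type $F_\infty$ (A.4). So $H^*_\Gamma(L/H;A)$ is countable. For such $H$, it follows from (2.1) that $\mathcal Q^i[H]$ is countable if and only if $H^i_\Gamma(L/H;\mathcal L_A)$ is.

Suppose that $H=S_kN$ has type $k\ge3$. We choose a smaller group $H'$ as follows, and call $(H,H')$ an *elementary pair*.

If $N\ne1$, choose a connected normal subgroup $N'$ of $H$ with $[N,N]\le N'\le N$ such that $N/N'$ is an irreducible $S_k$-module, and put $H'=S_kN'$. The Lie algebra of $L$ is the sum of $\mathfrak{sl}_k$ and copies of the trivial module, of $\mathbb R^k$ and of its dual. So there are two cases.

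- In the *normal case*, $N/N'$ is trivial as a module. Then $H'$ is normal in $H$, and $H/H'\cong\mathbb R$.
- In the *affine case*, $N/N'$ is $\mathbb R^k$ or its dual. Then $H$ acts on $H/H'\cong\mathbb R^k$ as the special affine group. We write $e_1,\dots,e_k$ for the standard or dual basis.

If $N=1$, we are in the *linear case*. We let $H'$ be the stabiliser of $e_k$, which has type $k-1$. Then $H/H'=\mathbb R^k\setminus\{0\}$.

For $3\le l\le k$, a chain of elementary pairs leads from $H$ down to $S_l$, through groups of type at least $l$.

In the affine and linear cases, let $W_j\subseteq(H/H')^{j+1}$ be the open set of affinely, respectively linearly, independent tuples. Its complement is a finite union of submanifolds of codimension at least $k-j$. For $j\le k-2$, the set $W_j$ is the $H$-orbit of $(0,e_k,\dots,e_{k-j+1})$, respectively $(e_k,\dots,e_{k-j})$. The stabiliser $H_j$ of this tuple has type $k-j$, respectively $k-j-1$, and $H_0=H'$.

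**Lemma 5.2.** *Fix $q\ge0$. Suppose that, for each $i<q$, the group $\mathcal Q^i$ vanishes on all subgroups of type at least $(i+4)^2$. Let $(H,H')$ be an elementary pair, with $H$ of type $k\ge(q+3)^2+3$. Then $\mathcal Q^q[H]\to\mathcal Q^q[H']$ is injective. In the affine and linear cases, its image is the equaliser of the two face maps $\mathcal Q^q[H']\rightrightarrows\mathcal Q^q[H_1]$.*

*Proof.* The normal case is Proposition 2.4(1). In the other cases, apply Lemma 2.2 to $L/H'\to L/H$. The $(j+1)$-fold fibre product contains $L/H_j$ as an open subset whose complement is null and has codimension at least $k-j$. Removing this complement does not change cohomology with coefficients in $\mathcal L_A$. It also does not change cohomology with coefficients in $A$ in degrees at most $k-j-2$. So $E_1^{j,i}=\mathcal Q^i[H_j]$ for $i+j\le k-3$, and in particular for $i+j\le q+1$.

If $i<q$ and $i+j\le q+1$, then $H_j$ has type at least
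$$k-j-1\ge(q+3)^2-(q-1-i)\ge(i+4)^2,$$
so $E_1^{j,i}=0$. Hence $\mathcal Q^q[H]=E_2^{0,q}$. ∎

**Theorem 5.3.** *In the situation of Notation 5.1, suppose that $A$ is a countable abelian group and that $q\ge0$. Suppose that a closed subgroup $H\le L$ has a normal subgroup of type $k\ge(q+4)^2$, and put $M=L/H$. Then*
$$\kappa^i\colon H^i(E\Gamma\times_\Gamma M;A)\to H^i(\Gamma,L^0(M,A))$$
*is bijective for all $i\le q$.*

*Proof.* By Proposition 2.4(1), it suffices to show that $\mathcal Q^q[H]=0$ whenever $H$ itself has type $k\ge(q+4)^2$. We argue by induction on $q$. Put $m=(q+3)^2+3$, so that $(q+4)^2=m+2q+4$.

*Step 1: injectivity.* By Lemma 5.2, if $H$ has type $k$ and $k\ge l\ge m$, then the restriction $\mathcal Q^q[H]\to\mathcal Q^q[S_l]$ is injective.

*Step 2: countability.* Suppose that $H$ has type $k\ge m+2q+2$. The injection $\mathcal Q^q[H]\to\mathcal Q^q[S_m]$ factors through $\mathcal Q^q[S_m\times F^{q+1}]$. The latter group is countable, by (5.1) and Proposition 2.4(3) with $Y=L/F^{q+1}$ and $J=S_m$. So $\mathcal Q^q[H]$ is countable.

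*Step 3: surjectivity.* Suppose that $(H,H')$ is an elementary pair and that $H$ has type $k\ge m+2q+4$. We claim that $\mathcal Q^q[H]\to\mathcal Q^q[H']$ is bijective. In the normal case, this follows from Step 2 and Proposition 2.4(2).

In the other cases we show that the two face maps of Lemma 5.2 agree. There is a closed one-parameter subgroup $J\le H$ that commutes with $S_{k-2}$ and contains an element $w$ carrying the first point of the standard pair in $W_1$ to the second. In the linear case, take the rotations of the last two coordinates. In the affine case, take $J=\exp(\mathbb R\xi)$, where $\xi\in\operatorname{Lie}(N)$ is an $S_{k-1}$-fixed lift of $e_k$. Such a lift exists by complete reducibility. In both cases $J$ acts freely and properly on the right of $L/S_{k-2}$.

Composed with $L/S_{k-2}\to L/H_1$, the two face maps $L/H_1\to L/H'$ become
$$gS_{k-2}\mapsto gH'\qquad\text{and}\qquad gS_{k-2}\mapsto gwH'.$$
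They differ by right translation by $w$. By Step 2 and Proposition 2.4(2), $J$ acts trivially on $\mathcal Q^q[S_{k-2}]$. By Step 1, $\mathcal Q^q[H_1]\to\mathcal Q^q[S_{k-2}]$ is injective. So the face maps agree on $\mathcal Q^q[H']$, and the claim follows.

Finally, let $H$ have type $k\ge(q+4)^2$. Applying Step 3 along a chain from $L$ to $S_k$ gives $\mathcal Q^q[S_k]\cong\mathcal Q^q[L]=\mathcal Q^q(\mathrm{pt})=0$. By Step 1, $\mathcal Q^q[H]=0$. ∎

The theorem covers $\mathbb R^n\setminus\{0\}$, the sphere $S^{n-1}$, and every partial flag manifold having a step of dimension $k$. Indeed, after conjugation, the stabiliser of such a flag contains as a normal subgroup the product of $S_k$ with its unipotent radical. For the affine group and $H=S_n$, the groupoid $\Gamma\ltimes M$ is Morita equivalent to $\mathrm{SL}_n(\mathbb Z)\ltimes\mathbb T^n$.

To deal with twists we also need real coefficients. We write $H^*_m$ for Moore's measurable cohomology.

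**Proposition 5.4.** *Suppose that $H\le L$ has type $k\ge(q+4)^2$. Then the inclusion of the constants in $L^0(X,\mathbb R)$ induces isomorphisms $H^i_m(H,\mathbb R)\cong H^i(\Gamma,L^0(L/H,\mathbb R))$ for all $i\le q$.*

*Proof.* Let $V=L^0(X,\mathbb R)/\mathbb R$. By (A.1), it suffices to show that $H^q_m(H,V)=0$. We argue by induction on $q$, with $m$ as above.

The injectivity statement of Lemma 5.2 holds for $H^*_m(\,\cdot\,,V)$. In the normal case, this is (A.1). In the other cases, resolve $V$ by the modules $L^0((H/H')^{j+1},V)$, which equal $L^0(H/H_j,V)$ for $j\le k-2$. By Shapiro's lemma, the resulting spectral sequence has $E_1^{j,i}=H^i_m(H_j,V)$ for these $j$, and the same count applies.

So $H^q_m(H,V)\to H^q_m(S_m,V)$ is injective. Since $k\ge m+2(q+2)$, it factors through $H^q_m(S_m\times F^{q+2},V)$. By Corollary 3.5(3), $H^i(F^{q+2},V)=0$ for all $i\le q$. So the intermediate group vanishes by (A.1). ∎

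## 6. Lie twists and smooth Cartan triples

In this section we translate the comparison theorems into statements about twists and Cartan subalgebras. Lie twists and smooth Cartan triples are as in [DS, Definitions 4.2 and 5.9]. Isomorphisms of twists are $\mathbb T$-equivariant and cover the identity map of the groupoid.

In Notation 4.1, if $\dim M>0$, then the kernel of the action of $\mathbf G(\mathcal O_S)$ on $M$ is central. So we can arrange that $\Gamma$ acts faithfully by a suitable choice of $Z$. Since the action is real analytic and $M$ is connected, it is then essentially free and topologically free.

**Theorem 6.1.** *In the situation of Notation 4.1, suppose that $\mathbf G$ is anisotropic over $K$, that $r\ge4$, and that $\Gamma$ acts faithfully on $M$. Let $U\subseteq M$ be a nonempty open set with $H^2(U;\mathbb Z)=H^3(U;\mathbb Z)=0$. Let $G$ be the reduction of $\Gamma\ltimes M$ to $U$, and let $\mathcal R$ be its orbit relation.*

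1. *Forgetting the smooth structure is a bijection from isomorphism classes of Lie twists over $G$ onto $H^2(\mathcal R;\mathbb T)$.*
2. *Suppose that $L^\infty(U)\subseteq\mathcal M$ is a Cartan subalgebra of a von Neumann algebra with separable predual, and that its equivalence relation is $\mathcal R$. Then there is a Lie twist $E$ over $G$, unique up to isomorphism, such that $\mathcal M$ is isomorphic over $L^\infty(U)$ to the von Neumann algebra of $(G,E)$. In particular, the inclusion is the weak closure of a smooth Cartan triple $(C^*_r(G;E),C_0(U),\mathscr N)$.*
3. *Any two Lie-twist structures on the same topological twist over $G$ are related by an automorphism of that twist.*

*Proof.* Since $\Gamma$ is dense in $L$, the set $U$ meets every orbit. So $G$ is Morita equivalent to $\Gamma\ltimes M$ and has the same sheaf cohomology. We have $H^i(U;\mathcal C^\infty_{\mathbb T})=H^{i+1}(U;\mathbb Z)=0$ for $i=1,2$. So by (A.6), Lie twists over $G$ are classified by $H^2_\Gamma(M;\mathcal C^\infty_{\mathbb T})$. Forgetting the smooth structure corresponds to the map from this group to $H^2_\Gamma(M;\mathcal L_{\mathbb T})=H^2(\mathcal R;\mathbb T)$. Theorem 4.4 now gives (1).

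By [FM], the inclusions in (2) are classified, up to isomorphism over $L^\infty(U)$, by $H^2(\mathcal R;\mathbb T)$. So (1) gives existence and uniqueness of $E$. Since $G$ is effective, [DS, Theorem 5.17] supplies $\mathscr N$. The regular representation of $C^*_r(G;E)$ associated with the Lebesgue measure class is faithful, and its image is weakly dense in $\mathcal M$.

In (3), the two Lie twists have the same measurable class, so they are isomorphic by (1). An isomorphism between them is an automorphism of the underlying topological twist. ∎

The condition on $U$ holds for any coordinate ball. It holds for $U=M$ when $M$ is a sphere of dimension other than $2$ or $3$. For a concrete example, take the norm-one group of a quaternion division algebra over $\mathbb Q$ that splits at infinity, acting on the projective line. Then $S$ may be any set of primes containing four at which the algebra splits.

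**Theorem 6.2.** *Let $\mathcal R$ be the orbit relation of $\mathrm{SL}_n(\mathbb Z)$ on $\mathbb T^n$, and let $\Gamma=\mathbb Z^n\rtimes\mathrm{SL}_n(\mathbb Z)$. Suppose that $n\ge(q+4)^2$. Then*
$$H^i(\mathcal R;A)\cong H^i(\Gamma,A)$$
*for $i\le q$ if $A$ is countable or $A=\mathbb R$, and for $i<q$ if $A=\mathbb T$. In particular, if $n\ge49$, then $H^2(\mathcal R;\mathbb T)\cong\mathbb Z/2$. Both classes are represented by Lie twists, namely those defined by constant $2$-cocycles on $\mathrm{SL}_n(\mathbb Z)$.*

*Proof.* We have $H^*(\mathcal R;A)=H^*(\Gamma,L^0(\mathbb R^n,A))$, and we consider the map induced by the inclusion of the constants. For countable $A$ it is bijective in degrees at most $q$, by Theorem 5.3 and contractibility of $\mathbb R^n$.

For $A=\mathbb R$, apply Proposition 5.4 to $H=L$ and to $H=S_n$. This identifies the map with the restriction $H^i_m(L,\mathbb R)\to H^i_m(S_n,\mathbb R)$, which is bijective for $i<n$ by (A.3). The five lemma, applied to $0\to\mathbb Z\to\mathbb R\to\mathbb T\to0$, gives the case $A=\mathbb T$.

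It remains to compute $H^2(\Gamma,\mathbb T)$. There is no nontrivial $\mathrm{SL}_n(\mathbb Z)$-invariant alternating bicharacter on $\mathbb Z^n$. We claim that also $H^1(\mathrm{SL}_n(\mathbb Z),\mathbb T^n)=0$. Let $c$ be a cocycle, and let $e_{ij}$ denote the elementary matrices. Given $l\ne i$, choose $k\notin\{i,j,l\}$. Since $e_{ij}$ and $e_{kl}$ commute,
$$(e_{kl}-1)c(e_{ij})=(e_{ij}-1)c(e_{kl}),$$
which forces the $l$th coordinate of $c(e_{ij})$ to vanish. Let $t_{ij}$ be its $i$th coordinate. The relation $[e_{ij},e_{jk}]=e_{ik}$ gives $t_{ik}=t_{jk}$. So $t_{ik}=t_k$ depends only on $k$, and $c$ is the coboundary of $(t_1,\dots,t_n)$.

By the Hochschild–Serre spectral sequence, $H^2(\Gamma,\mathbb T)=H^2(\mathrm{SL}_n(\mathbb Z),\mathbb T)$. This group is $\mathbb Z/2$ by [Mi, §§5, 10]. Constant cocycles define Lie twists by [DS, Corollary 4.7]. ∎

**Remark 6.3.** The existence statements in Theorems 6.1 and 6.2 concern von Neumann algebras. They imply that every continuous twist over these groupoids is *measurably* isomorphic to a Lie twist. We do not claim that the isomorphism can be chosen to be continuous. The uniqueness statement, Theorem 6.1(3), does hold in the topological category.

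**Remark 6.4.** Anisotropy is used only to control smooth cochains in Theorem 4.4, and we do not know whether it can be dropped there. We have not tried to optimise the bound $(q+4)^2$. The results of [BBBS] suggest that a bound linear in $q$ should suffice.

## Appendix A. Quoted results

We collect here the published results used in the proofs.

**(A.1) Moore cohomology** [Mo]. For a locally compact second-countable group $J$, the functor $H^*_m(J,\cdot)$ on Polish modules has long exact sequences. For a closed subgroup $J'$, Shapiro's lemma gives $H^*_m(J,L^0(J/J',V))\cong H^*_m(J',V)$. If $J'$ is normal and $H^i_m(J',V)=0$ for $i<q$, then $H^i_m(J,V)=0$ for $i<q$, and restriction to $J'$ is injective in degree $q$. For $\Gamma\le L$ discrete and $H\le L$ closed, Shapiro's lemma also gives an isomorphism
$$H^*_m(H,L^0(\Gamma\backslash L,A))\cong H^*(\Gamma,L^0(L/H,A))$$
that is natural in $H$.

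**(A.2) Wigner's theorem** [W, Theorems 2 and 4]; see also [AM, §1.1]. Let $J$ be a Lie group and $B$ a countable discrete $J$-module. The inclusion $B\subseteq\mathcal L_B$ of sheaves on the nerve $J^\bullet$ induces an isomorphism $H^*(BJ;B)\to H^*_m(J,B)$.

Wigner shows that the sheaf cohomology of continuous functions on $J^\bullet$ and Moore cohomology are effaceable cohomological functors on a class of Polish modules containing the discrete ones. The inclusion of continuous functions in measurable functions induces a morphism between these functors that is the identity in degree zero. It is therefore his isomorphism.

**(A.3) Real coefficients.** For a Lie group $J$, the inclusions of smooth in continuous, and of continuous in measurable, real cochains induce isomorphisms on cohomology [HM], [AM, Theorem A]. The continuous cohomology of $\mathrm{SL}_n(\mathbb R)$ with coefficients in a nontrivial irreducible finite-dimensional representation vanishes [BW]. Applying this to the exterior powers of $\mathbb R^n$ shows that restriction from $\mathbb R^n\rtimes\mathrm{SL}_n(\mathbb R)$ to $\mathrm{SL}_n(\mathbb R)$ is bijective on real cohomology in degrees below $n$.

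**(A.4) Arithmetic groups.** In Notation 4.1, $L$ is connected, and $\Gamma$ is dense in $L$ by strong approximation. If $S$ is finite, then $\Gamma$ is a lattice in $L\times P$, cocompact when $\mathbf G$ is anisotropic over $K$ [PR]. At an isotropic place $v$, the group $\mathbf G(K_v)$ acts on its contractible, locally finite building with compact open stabilisers, preserving types and transitively on chambers [T]. It has no almost invariant vectors in $L^2_0(\mathbf G(K)\backslash\mathbf G(\mathbb A_K))$ [C], a space that contains $L^2_0(X)$.

The lattices of Notation 5.1 are arithmetic [Ma], and hence of type $F_\infty$ [BSe].

**(A.5) Temperedness.** Suppose that $n\ge3$ and that a unitary representation of $\mathrm{SL}_n(\mathbb R)$ has no nonzero invariant vectors. Then its restriction to a diagonal block $\mathrm{SL}_2(\mathbb R)$ is weakly contained in the regular representation [HT, Chapter V, §3.3]. So a discrete nonamenable subgroup of the block has no almost invariant vectors. This applies to $L^2_0(X)$ in Notation 5.1. In the affine case we also use Mautner's lemma, by which a vector fixed by $\mathrm{SL}_n(\mathbb R)$ is fixed by $L$.

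**(A.6) Twists** [K2], [TXL, §2]. For an étale Lie groupoid $G$ with unit space $U$, the group $\operatorname{Tw}^\infty(G)$ of isomorphism classes of Lie twists fits into an exact sequence
$$H^1(U;\mathcal C^\infty_{\mathbb T})\to\operatorname{Tw}^\infty(G)\to H^2(G;\mathcal C^\infty_{\mathbb T})\to H^2(U;\mathcal C^\infty_{\mathbb T}).$$
The class of a twist is represented by the Čech cocycle that compares local smooth sections and their products. Read with coefficients in $\mathcal L_{\mathbb T}$, the same cocycle represents the class of the underlying measurable twist.
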